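\documentclass[twoside,12pt,leqno]{amsproc}
\usepackage{amssymb,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\C}{\textup{\textsf{C}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Soluble groups and lawless groups]{Soluble groups and lawless groups\\ with the same Cayley digraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
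A group is \emph{lawless} if no nontrivial word vanishes identically on it. We consider whether lawlessness is a quasi-isometry invariant of finitely generated groups, and show that it is not. For every prime $p$, some Cayley digraph of the soluble group $\C_p\wr(\C_p\wr\Z)$ is also a Cayley digraph of continuum many groups, each of which contains all finite $p$-groups. We also obtain a torsion-free soluble group that is bi-Lipschitz equivalent to a torsion-free lawless group. It follows that uniform amenability and finiteness of the girth are not quasi-isometry invariants either.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a group generated by a finite set $S$. The \emph{Cayley digraph} $\Cay(G,S)$ has vertex set $G$, and an arc from $g$ to $gs$ whenever $g\in G$ and $s\in S$. Distance in the underlying graph makes $G$ a metric space. Two finitely generated groups are \emph{bi-Lipschitz equivalent} if some bijection between them changes distances by at most a constant factor. They are \emph{quasi-isometric} if the same is true of a coarsely dense subset of each. Neither relation depends on the generating sets.

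A \emph{law} of $G$ is a nontrivial element of a free group that lies in the kernel of every homomorphism from that free group to $G$. For instance, soluble groups and groups of finite exponent have laws. A group with no law is \emph{lawless}. We study the following problem.

\begin{problem}\label{MainProblem}
Is having a law a quasi-isometry invariant? In particular, must a group that is quasi-isometric to a soluble group have a law?
\end{problem}

Several results point towards a positive answer. By Gromov's theorem~\cite{Gromov}, a group quasi-isometric to a nilpotent group is virtually nilpotent, and the corresponding statement for polycyclic groups is the subject of the recent preprint~\cite{OAI}. Dru\c{t}u and Sapir showed that every law leaves a trace on the geometry: if a finitely generated group has a law and is not virtually cyclic, then its asymptotic cones have no cut points~\cite{DS}.

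On the other hand, Erschler showed that virtual solubility is not a quasi-isometry invariant~\cite{Erschler}. Her method is to replace a factor of a wreath product by a bi-Lipschitz equivalent group, as in passing from $\C_{60}\wr\Z$ to $\Alt(5)\wr\Z$. (All our wreath products are restricted.) This does not settle Problem~\ref{MainProblem}, because a wreath product has a law exactly when both factors do. The groups quasi-isometric to $\C_m\wr\Z$ were studied further in~\cite{EFW,CFK}, and Akhmedov has used perturbations of wreath products to study failures of quasi-isometric rigidity~\cite{Akhmedov}. As far as we are aware, no soluble group was known to be quasi-isometric to a lawless group.

Our main result answers both parts of Problem~\ref{MainProblem} in the negative, with an isomorphism of digraphs in place of a quasi-isometry.

\begin{theorem}\label{theo:main}
Let $p$ be a prime and let $W=\C_p\wr(\C_p\wr\Z)$. There is a connected digraph of out-valency $p+1$ that is a Cayley digraph of $W$, and also of $2^{\aleph_0}$ pairwise non-isomorphic lawless groups. Each of the latter contains a copy of every finite $p$-group.
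\end{theorem}

The group $W$ is soluble of derived length $3$, and has the law $[u,v]^{p^2}$. When $p=2$, the underlying graph has valency $5$. Although Theorem~\ref{theo:main} detects lawlessness through finite subgroups, torsion can be avoided.

\begin{theorem}\label{theo:tf}
There is a finitely generated torsion-free soluble group, of derived length at most $3$, that is bi-Lipschitz equivalent to $2^{\aleph_0}$ pairwise non-isomorphic finitely generated torsion-free lawless groups.
\end{theorem}

Our construction has a parallel in work of Giudici, Glasby, Li and Verret on local actions in finite digraphs~\cite{GGLV}. They build an arc-transitive digraph from an isomorphism between two subgroups of a vertex-stabiliser~\cite[Theorem~3.1]{GGLV}. Taking this isomorphism to be a shift of direct factors, they realise a finite group and the direct product of its composition factors as the two local actions of one digraph~\cite[Proposition~3.7]{GGLV}. Thus a shift can trade an arbitrary $p$-group for an elementary abelian one. In their construction the valency is the order of the group. In ours, the composition factors are spread over the vertices of a directed tree, so that a shift needs to absorb only one of them at each step. A single digraph of fixed valency then makes the trade for all finite $p$-groups at once.

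One ingredient is due to Le Boudec~\cite{LeBoudec}, whose construction is the closest to ours. He records the exceptional local permutations of a tree automorphism as a finitely supported function, and so obtains simple groups that are quasi-isometric to wreath products over free groups. The groups on both sides of his examples contain nonabelian free subgroups. We use the same device over a soluble group.

We define a family of groups $G_f$ in Section~\ref{sec:family} and compare their Cayley digraphs in Section~\ref{sec:compare}. Their algebraic properties are established in Section~\ref{sec:prelim}, and the two theorems follow in Section~\ref{sec:proofs}. These proofs use only textbook facts. Two further properties, uniform amenability and finite girth, are treated in Examples~\ref{ex:amenable} and~\ref{ex:girth}.

\section{A family of groups acting on a directed tree}\label{sec:family}

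Throughout, $p$ is a prime, $\F$ is the field of order $p$, and $R$ is either $\F$ or $\Z$. The first choice leads to Theorem~\ref{theo:main} and the second to Theorem~\ref{theo:tf}. A bar denotes reduction modulo $p$, and groups act on the left.

Let $K=\F((x))$ be the field of formal Laurent series and let $O=\F[[x]]$. A \emph{ball} is a subset $v=z+x^iO$ of $K$, with $z\in K$ and $i\in\Z$. Its \emph{height} is $h(v)=i$. Any two balls are nested or disjoint. Drawing an arc from each ball of height $i$ to the $p$ balls of height $i+1$ inside it gives a directed tree $T$, of in-valency $1$ and out-valency $p$.

Let $\Sigma$ be the group of those permutations $\gamma$ of $K$ for which there is an integer $n(\gamma)$ such that
$$
\gamma(z+x^iO)=\gamma(z)+x^{i+n(\gamma)}O\qquad\text{for all $z\in K$ and $i\in\Z$}.
$$
Then $\Sigma$ acts on $T$, and $\gamma\mapsto n(\gamma)$ is a homomorphism. For $f\in O$, define
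$$
\tau(z)=xz,\qquad \alpha(z)=z+1,\qquad
\sigma_f(z)=\begin{cases} z+f&\text{if $z\in O$,}\\ z&\text{otherwise.}\end{cases}
$$
These permutations lie in $\Sigma$, with $n(\tau)=1$ and $n(\alpha)=n(\sigma_f)=0$. (The map $\sigma_f$ translates each ball inside $O$, and preserves every other ball.)

Let $M_i$ be the span in $\F[x^{\pm1}]$ of the monomials of degree less than $i$. Let $X$ be the set of pairs $(v,y)$, where $v$ is a ball and $y$ is a coset of $M_{h(v)}$ in $\F[x^{\pm1}]$, and put $o=(O,M_0)$. Form the group $D=R[x^{\pm1}]\rtimes\Sigma$, in which $\gamma$ acts on $R[x^{\pm1}]$ as multiplication by $x^{n(\gamma)}$. This group acts on $X$ by
$$
(q,\gamma)(v,y)=\bigl(\gamma(v),\ \bar q+x^{n(\gamma)}y\bigr).
$$
It therefore acts on the group $R^{(X)}$ of finitely supported functions from $X$ to $R$. We write $[\xi]$ for the characteristic function of a point $\xi\in X$.

Let $E=R^{(X)}\rtimes D$, acting on $X$ through $D$. Its elements are triples $g=(\delta,q,\gamma)$, and they multiply by the rule
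$$
g\cdot(\delta',q',\gamma')=\bigl(\delta+g\delta',\ q+x^{n(\gamma)}q',\ \gamma\gamma'\bigr).
$$
We call $(\delta,q,n(\gamma))$ the \emph{coordinates} of $g$.

\begin{definition}
For $f\in O$, let $G_f$ be the subgroup of $E$ generated by
$$
s_f=([o],0,\sigma_f),\qquad a=(0,1,\alpha)\qquad\text{and}\qquad t=(0,0,\tau).
$$
\end{definition}

Let $g=(\delta,q,\gamma)\in E$, let $n=n(\gamma)$ and let $j\in\Z$. Then $go=(\gamma(O),\bar q+M_n)$. Since $s_f$ fixes $o$, we also have
\begin{equation}\label{eq:moves}
\begin{aligned}
gs_f^j&=(\delta+j[go],\ q,\ \gamma\sigma_f^j),\\
ga^j&=(\delta,\ q+jx^n,\ \gamma\alpha^j),\\
gt^j&=(\delta,\ q,\ \gamma\tau^j).
\end{aligned}
\end{equation}

We first identify the soluble member of the family.

\begin{lemma}\label{lem:G0}
The group $G_0$ is soluble of derived length at most $3$, and is isomorphic to $\C_p\wr(\C_p\wr\Z)$ if $R=\F$. Every triple in $R^{(X)}\times R[x^{\pm1}]\times\Z$ is the coordinate triple of exactly one element of $G_0$.
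\end{lemma}
\begin{proof}
The group $Q=\langle a,t\rangle$ consists of the elements $(0,q,z\mapsto x^nz+\bar q)$ with $q\in R[x^{\pm1}]$ and $n\in\Z$. Thus $Q\cong R\wr\Z$, which is metabelian. The element just displayed sends $o$ to $(\bar q+x^nO,\bar q+M_n)$. The first entry of this pair records $n$ and the coefficients of $\bar q$ in degrees less than $n$, and the second records the remaining coefficients. Hence $Q$ acts on $X$ through the regular action of its quotient $\C_p\wr\Z$. As $s_0=([o],0,1)$, it follows that $G_0=R^{(X)}\rtimes Q$, which gives all the assertions.
\end{proof}

The descriptions of $\C_p\wr\Z$ used in this proof are standard. See~\cite[Section~3.1]{NP} for an action by affine maps on power series, and~\cite{Woess} for its action on $X$, which is the vertex set of a Diestel--Leader graph.

For $\delta\in R^{(X)}$ and $w\in K$, put
$$
\langle\delta,w\rangle=\sum_{(u,y)\in X,\ w\in u}\overline{\delta(u,y)}\,x^{h(u)}.
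$$
This is a finite sum, and it is additive in $\delta$. The next lemma expresses the permutation $\gamma$ in terms of the coordinates.

\begin{lemma}\label{lem:form}
If $g=(\delta,q,\gamma)\in G_f$ and $n=n(\gamma)$, then
\begin{equation}\label{eq:form}
\gamma(z)=x^nz+\bar q+f\,\langle\delta,\gamma(z)\rangle\qquad\text{for all $z\in K$}.
\end{equation}
In particular, an element of $G_f$ is determined by its coordinates.
\end{lemma}
\begin{proof}
The identity satisfies~\eqref{eq:form}, so it suffices to show that, if $g$ does, then so do the three elements in~\eqref{eq:moves}. For $ga^j$ and $gt^j$, replace $z$ in~\eqref{eq:form} by $z+j$ and by $x^jz$, respectively.

For $gs_f^j$, let $w=\gamma\sigma_f^j(z)$. Let $\epsilon=1$ if $z\in O$, and let $\epsilon=0$ otherwise. As $\sigma_f$ preserves $O$, we have $w\in\gamma(O)$ if and only if $z\in O$. The ball $\gamma(O)$ has height $n$, and so $\langle[go],w\rangle=\epsilon x^n$. Applying~\eqref{eq:form} at the point $\sigma_f^j(z)=z+\epsilon jf$, we get
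$$
w=x^nz+\epsilon jx^nf+\bar q+f\langle\delta,w\rangle=x^nz+\bar q+f\,\langle\delta+j[go],w\rangle,
$$
which is~\eqref{eq:form} for $gs_f^j$.

Finally,~\eqref{eq:form} gives $\gamma^{-1}(w)=x^{-n}(w-\bar q-f\langle\delta,w\rangle)$ for all $w\in K$. Hence $\delta$, $q$ and $n$ determine $\gamma$.
\end{proof}

\begin{remark}
Each $G_f$ is arc-transitive on $T$. If $H$ is the stabiliser of the vertex $O$, then the stabilisers of an arc into $O$ and of an arc out of $O$ are $H_-=H$ and $H_+=tHt^{-1}$. This is an infinite version of the configuration in~\cite[Theorem~3.1]{GGLV}, with the shift $t$ providing the isomorphism from $H_-$ to $H_+$.
\end{remark}

\section{A comparison of Cayley digraphs}\label{sec:compare}

By Lemma~\ref{lem:form}, the groups $G_f$ and $G_0$ differ through the term $f\langle\delta,\gamma(z)\rangle$. We remove this difference by moving the part of degree less than $n$ into the coordinate $q$. Multiplication by $t$ raises $n$ by one, so it moves just one more coefficient. This is the content of the following result.

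\begin{theorem}\label{theo:compare}
Let $f\in O$. There are a bijection $\Phi\colon G_f\to G_0$ with $\Phi(1)=1$, and a function $c\colon G_f\to\{0,\ldots,p-1\}$, such that $c(ga)=c(g)$ and
\begin{equation}\label{eq:Phi}
\Phi(gs_f)=\Phi(g)s_0,\qquad \Phi(ga)=\Phi(g)a,\qquad \Phi(gt)=\Phi(g)a^{c(g)}t
\end{equation}
for all $g\in G_f$.
\end{theorem}
\begin{proof}
Let $g=(\delta,q,\gamma)\in G_f$, let $n=n(\gamma)$ and let $v=\gamma(O)$, a ball of height $n$. Put
$$
\theta(g)=f\sum_{(u,y)\in X,\ u\supseteq v}\overline{\delta(u,y)}\,x^{h(u)}\in K.
$$
This depends only on $\delta$ and $v$. Let $c_i\in\{0,\ldots,p-1\}$ represent the coefficient of $x^i$ in $\theta(g)$, and put
$$
e(g)=\sum_{i<n}c_ix^i\in R[x^{\pm1}]\qquad\text{and}\qquad c(g)=c_n.
$$
The sum is finite because $\theta(g)$ is a Laurent series. Using Lemma~\ref{lem:G0}, we define $\Phi(g)$ to be the element of $G_0$ with coordinates $(\delta,q+e(g),n)$. Clearly $\Phi(1)=1$.

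We first show that
\begin{equation}\label{eq:position}
\Phi(g)o=go.
\end{equation}
The point $\gamma(0)$ lies in $v$, so a ball containing $\gamma(0)$ either contains $v$ or has height greater than $n$. Since $f\in O$, equation~\eqref{eq:form} yields
$$
\gamma(0)\equiv\bar q+\theta(g)\equiv\bar q+\overline{e(g)}\pmod{x^nO}.
$$
Thus the first entry of $\Phi(g)o$, namely $\bar q+\overline{e(g)}+x^nO$, is $v$. Its second entry is $\bar q+M_n$, because $\overline{e(g)}\in M_n$. This proves~\eqref{eq:position}.

We now verify~\eqref{eq:Phi}, using~\eqref{eq:moves} in both groups. Passing from $g$ to $gs_f$ leaves $q$, $n$ and $v$ unchanged and adds $[go]$ to $\delta$. Hence $\theta(gs_f)=\theta(g)+x^nf$ and $e(gs_f)=e(g)$. So $\Phi(gs_f)$ has coordinates $(\delta+[go],q+e(g),n)$. By~\eqref{eq:position}, these are the coordinates of $\Phi(g)s_0$.

Passing from $g$ to $ga$ leaves $\delta$, $n$ and $v$ unchanged, since $\alpha(O)=O$. Hence $\theta(ga)=\theta(g)$, so that $e(ga)=e(g)$ and $c(ga)=c(g)$. Both $\Phi(ga)$ and $\Phi(g)a$ therefore have coordinates $(\delta,q+e(g)+x^n,n)$.

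Passing from $g$ to $gt$ leaves $\delta$ and $q$ unchanged and replaces $v$ by its out-neighbour $v'=\gamma(xO)$, of height $n+1$. The balls containing $v'$ are $v'$ itself and the balls containing $v$. Hence $\theta(gt)\equiv\theta(g)$ modulo $x^{n+1}O$, and $e(gt)=e(g)+c(g)x^n$. Both $\Phi(gt)$ and $\Phi(g)a^{c(g)}t$ therefore have coordinates $(\delta,q+e(g)+c(g)x^n,n+1)$. This proves~\eqref{eq:Phi}.

It remains to show that $\Phi$ is bijective. The element $\Phi(g)$ determines $\delta$, $n$ and $q+e(g)$ and, by~\eqref{eq:position}, it determines $v$. From $\delta$ and $v$ we recover $\theta(g)$, then $e(g)$, and then $q$. By Lemma~\ref{lem:form}, $\Phi$ is injective.

By~\eqref{eq:Phi}, the image of $\Phi$ is closed under right multiplication by $s_0^{\pm1}$ and $a^{\pm1}$. Since $c$ is constant on the cosets $g\langle a\rangle$, it also follows from~\eqref{eq:Phi} that
\begin{equation}\label{eq:inverse}
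\Phi(g)t=\Phi\bigl(ga^{-c(g)}t\bigr)\qquad\text{and}\qquad
\Phi(g)t^{-1}=\Phi\bigl(gt^{-1}a^{c(gt^{-1})}\bigr).
\end{equation}
So the image is closed under right multiplication by $t^{\pm1}$ as well. It contains $1$, and hence is all of $G_0$.
\end{proof}

\begin{corollary}\label{cor:compare}
For every $f\in O$, the groups $G_f$ and $G_0$ are bi-Lipschitz equivalent. If $R=\F$ and $S_f=\{s_f,t,at,\ldots,a^{p-1}t\}$, then $\Phi$ is an isomorphism from $\Cay(G_f,S_f)$ to $\Cay(G_0,S_0)$.
\end{corollary}
\begin{proof}
Measure distances with the generating sets $\{s_f,a,t\}$ and $\{s_0,a,t\}$. By~\eqref{eq:Phi} and~\eqref{eq:inverse}, both $\Phi$ and $\Phi^{-1}$ send adjacent vertices to vertices at distance at most $p$. This gives the first statement.

If $R=\F$, then $a$ has order $p$. Since $\Phi(ga^jt)=\Phi(g)a^{j+c(g)}t$ and $\Phi(gs_f)=\Phi(g)s_0$, we have $\Phi(gS_f)=\Phi(g)S_0$ for all $g\in G_f$. This gives the second statement.
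\end{proof}

\section{Algebraic preliminaries to the main theorems}\label{sec:prelim}

Let $U_1=\C_p$, and let $U_k=U_{k-1}\wr\C_p$ for $k\geq2$. Recall that $U_k$ is isomorphic to a Sylow $p$-subgroup of $\Sym(p^k)$, and so contains every group of order $p^k$. Permutation groups with many elements of small support are a familiar source of lawless groups (see~\cite{Abert}). In our case the relevant subgroups can be written down.

\begin{lemma}\label{lem:lawless}
If $f\neq0$, then $G_f$ is lawless. If, in addition, $R=\F$, then $G_f$ contains a copy of every finite $p$-group.
\end{lemma}
\begin{proof}
Choose $d\geq1$ such that $f\notin x^dO$. For $k\geq1$, let
$$
P_k=\langle t^{id}s_ft^{-id}\mid 0\leq i<k\rangle,
$$
and let $P_k^*$ be the image of $P_k$ in $\Sigma$. We show by induction that $P_k^*\cong U_k$. The permutation $\sigma_f$ has order $p$, which deals with $k=1$. If $k\geq2$, then $P_k^*$ is generated by $\sigma_f$ and $B=\tau^dP_{k-1}^*\tau^{-d}$. The group $B$ fixes every point outside $x^dO$, while $\sigma_f$ cyclically permutes the $p$ disjoint balls $jf+x^dO$ with $j\in\F$. Hence $P_k^*\cong B\wr\C_p\cong U_k$.

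A law of $G_f$ would thus be a law of every finite $p$-group. There is no such law, as free groups are residually finite $p$-groups.

Now let $R=\F$ and let $Y=\{(v,M_{h(v)})\mid v\text{ a ball}\}\subseteq X$. Each $g=(\delta,q,\gamma)\in P_k$ has $q=0$ and $n(\gamma)=0$, and so preserves $Y$. The generator $t^{id}s_ft^{-id}$ has first coordinate $[t^{id}o]$, and $t^{id}o\in Y$. It follows that $\delta$ is supported on $Y$. Suppose that $\gamma=1$. By~\eqref{eq:form}, $\langle\delta,w\rangle=0$ for all $w\in K$. If $w$ lies in the ball $v$, then the coefficient of $x^{h(v)}$ in $\langle\delta,w\rangle$ is $\delta(v,M_{h(v)})$. Hence $\delta=0$ and $g=1$. We conclude that $P_k\cong P_k^*\cong U_k$.
\end{proof}

\begin{lemma}\label{lem:tf}
If $R=\Z$, then $G_f$ is torsion-free for every $f\in O$.
\end{lemma}
\begin{proof}
Suppose that $g=(\delta,q,\gamma)\in G_f$ is nontrivial and has finite order $m$. The last two coordinates define a homomorphism from $G_f$ to the torsion-free group $\Z\wr\Z$, so $q=0$ and $n(\gamma)=0$. By Lemma~\ref{lem:form}, $\delta\neq0$. Choose $\xi=(v,y)$ in the support of $\delta$ with $h(v)$ as small as possible. Then $\langle\delta,w\rangle\in x^{h(v)}O$ for all $w\in K$, and~\eqref{eq:form} shows that $\gamma(v)=v$. Thus $g$ fixes $\xi$. The first coordinate of $g^m$ is $\delta+g\delta+\cdots+g^{m-1}\delta$, and its value at $\xi$ is $m\delta(\xi)\neq0$. This contradicts $g^m=1$.
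\end{proof}

\begin{lemma}\label{lem:many}
For either choice of $R$, the groups $G_f$ with $f\neq0$ fall into $2^{\aleph_0}$ isomorphism classes.
\end{lemma}
\begin{proof}
We show that $f$ can be read off from the relations satisfied by the triple $(s_f,a,t)$. Let $k\geq1$, and let $b\in\Z[x]$ have coefficients $b_i$ and degree less than $k$. Put
$$
r=t^ks_ft^{-k}\qquad\text{and}\qquad u=\prod_{i=0}^{k-1}t^ia^{b_i}t^{-i}.
$$
The element $r$ has coordinates $([t^ko],0,0)$, where $t^ko=(x^kO,M_k)$. As $\bar b\in M_k$, the element $uru^{-1}$ has coordinates $([(\bar b+x^kO,M_k)],0,0)$. Both $s_f$ and $r$ fix $o$, so the first coordinate of $s_frs_f^{-1}$ is
$$
[o]+[s_ft^ko]-[o]=[(f+x^kO,M_k)],
$$
and its other coordinates are zero. By Lemma~\ref{lem:form}, the relation $s_frs_f^{-1}=uru^{-1}$ holds if and only if $f\equiv\bar b$ modulo $x^kO$. Letting $k$ and $b$ vary, we recover $f$.

A finitely generated group has only countably many generating triples, and so it is isomorphic to $G_f$ for at most countably many $f$. As $|O|=2^{\aleph_0}$, the result follows.
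\end{proof}

\section{Proofs of Theorems~\ref{theo:main} and~\ref{theo:tf}}\label{sec:proofs}

\subsection{The case $R=\F$}
By Lemma~\ref{lem:G0}, $G_0\cong W$. The set $S_0$ generates $G_0$ and has $p+1$ elements, so $\Cay(G_0,S_0)$ is connected and has out-valency $p+1$. By Corollary~\ref{cor:compare}, it is isomorphic to a Cayley digraph of every $G_f$. By Lemmas~\ref{lem:lawless} and~\ref{lem:many}, the groups $G_f$ with $f\neq0$ are lawless, contain all finite $p$-groups, and fall into $2^{\aleph_0}$ isomorphism classes. This proves Theorem~\ref{theo:main}.

\subsection{The case $R=\Z$}
By Lemma~\ref{lem:G0}, $G_0$ is soluble of derived length at most $3$. Every $G_f$ is torsion-free by Lemma~\ref{lem:tf}, and is bi-Lipschitz equivalent to $G_0$ by Corollary~\ref{cor:compare}. Lemmas~\ref{lem:lawless} and~\ref{lem:many} now give Theorem~\ref{theo:tf}.

\section{Examples arising from Theorem~\ref{theo:main}}\label{sec:examples}

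In this section, $R=\F$ and $f=1$. Our first example shows that $\Phi$ carries out the trade described in Section~\ref{sec:intro}.

\begin{example}
Take $d=1$ in the proof of Lemma~\ref{lem:lawless}, and let $Y_k$ be the set of $(v,M_{h(v)})$ with $v\subseteq O$ and $h(v)<k$. An element $g$ of $P_k$ has coordinates $(\delta,0,0)$ with $\delta$ supported on $Y_k$, and so $e(g)=0$. Hence $\Phi(P_k)\subseteq\F^{(Y_k)}$. Since $|Y_k|=(p^k-1)/(p-1)$, the two sets have the same size. Thus $\Phi$ maps $P_k$, a copy of a Sylow $p$-subgroup of $\Sym(p^k)$, onto the direct product of its composition factors. For $p=k=2$, it maps a dihedral group of order $8$ onto $\C_2^3$.
\end{example}

A group $H$ is \emph{uniformly amenable} if, for every $\varepsilon>0$ and every finite $S\subseteq H$, there is a nonempty finite $A\subseteq H$, of size bounded in terms of $\varepsilon$ and $|S|$, such that $|sA\setminus A|\leq\varepsilon|A|$ for all $s\in S$.

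\begin{example}\label{ex:amenable}
Soluble groups are uniformly amenable, and every uniformly amenable group has a law~\cite{Keller}. Hence $G_0$ is uniformly amenable and $G_1$ is not. Unlike amenability, uniform amenability is therefore not a quasi-isometry invariant.
\end{example}

The \emph{girth} of a finitely generated group, introduced by Schleimer~\cite{Schleimer}, is the supremum over its finite generating sets of the length of a shortest nontrivial relation. A noncyclic group with a law has finite girth, because it has a law in two variables and this can be evaluated at two of the generators. The argument in our last example follows the treatment of wreath products by Bartholdi and Erschler~\cite{BE}.

\begin{example}\label{ex:girth}
Applying $\Phi$ in each coordinate shows that $G_1\wr\Z$ and $G_0\wr\Z$ have isomorphic Cayley digraphs. The second group is soluble and noncyclic, so it has finite girth. We show that the first has infinite girth.

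Write $H=G_1=\langle h_1,h_2,h_3\rangle$, let $u$ generate $\Z$ and fix $\ell\geq1$. The derived subgroup $H'$ is lawless, since $H$ is. A nontrivial reduced word in $u,y_1,y_2,y_3$ with exponent sum zero in $u$ is a nontrivial word in the free generators $u^jy_iu^{-j}$. We can therefore make its value nontrivial at a chosen integer by assigning suitable values in $H'$ to the functions $y_i\colon\Z\to H$ near that integer. Do this at well-separated integers for the finitely many such words of length at most $\ell$, keeping all the assigned positions inside an interval $I=[0,N]$. Then put $y_i(2i(N+1))=h_i$, and let all unassigned values be $1$. Words with nonzero exponent sum in $u$ are nontrivial in any case, so $u,y_1,y_2,y_3$ satisfy no nontrivial relation of length at most $\ell$.

Let $J=\langle u,y_1,y_2,y_3\rangle$. Conjugating $y_i$ by a power of $u$ gives $z_i\in J$, supported on $\{0\}\cup(I-2i(N+1))$, with $z_i(0)=h_i$. These three sets meet pairwise only in $0$. The commutators $[z_i,z_j]$ and their conjugates under $\langle z_1,z_2,z_3\rangle$ thus generate the copy of $H'$ at $0$, and so $J$ contains the copy of $H'$ at every integer. All values of $z_i$ away from $0$ lie in $H'$, so $J$ contains the copy of $H$ at $0$. Hence $J=H\wr\Z$. As $\ell$ was arbitrary, this group has infinite girth.
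\end{example}

The group $W$ is neither metabelian nor finitely presented. We do not know whether a metabelian group, or a finitely presented group with a law, can be quasi-isometric to a lawless group.

\end{document}
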